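# The square-root threshold for uniqueness of g-measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $g$ be a positive continuous $g$-function on a finite alphabet and let $r_n=\operatorname{var}_n\log g$. Berger, Conache, Johansson and Öberg proved that the $g$-measure is unique if $\limsup\sqrt n\,r_n<2$. They conjectured that uniqueness can fail when this limsup is finite, and asked whether $2$ is the critical constant. We prove the conjecture and show that the critical constant lies between $2\sqrt2$ and $4.2$. We also construct a monotone $g$-function with several $g$-measures whose variations lie in $\ell^p$ for every $p>2$. This answers a question of Berger, Hoffman and Sidoravicius.

## 1. Introduction

Let $A$ be a finite alphabet with at least two letters. A *past* is a sequence $x=(\dots,x_{-2},x_{-1})$ in $A$. A *$g$-function* is a continuous, strictly positive function $g(b\mid x)$ with $\sum_{b\in A}g(b\mid x)=1$. A *$g$-measure*, or Doeblin measure, is the law of a stationary process $(X_t)_{t\in\mathbb Z}$ such that
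$$\mathbb P(X_t=b\mid X_s,\ s<t)=g(b\mid \dots,X_{t-2},X_{t-1}).$$
At least one $g$-measure always exists.

Write $\operatorname{var}_nF$ for the supremum of $|F(x)-F(y)|$ over pasts that agree in their last $n$ symbols. For $g$ and $\log g$ we also take the supremum over $b$. Put $r_n=\operatorname{var}_n\log g$.

### Previous results

The problem of how fast $r_n$ must decay to force uniqueness goes back to Doeblin and Fortet [5], who proved uniqueness when $\sum r_n<\infty$. Uniqueness was later proved under each of the following conditions:

- $\sum r_n^2<\infty$ (Johansson and Öberg [6]);
- $r_n=o(n^{-1/2})$ (Johansson, Öberg and Pollicott [7]);
- $\limsup\sqrt n\,r_n<2$ (Berger, Conache, Johansson and Öberg [1]).

Bramson and Kalikow [3] gave the first example of non-uniqueness. It is monotone, but its variations lie in no $\ell^p$ with $p<\infty$. The best previous examples are those of Berger, Hoffman and Sidoravicius [2], analysed further in [4]. For each $\varepsilon>0$ they give a non-monotone example with $r_n=O(n^{-1/2+\varepsilon})$.

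Define
$$c^*=\inf\Big\{\limsup_{n\to\infty}\sqrt n\,r_n:\ g\text{ has more than one $g$-measure}\Big\}.$$
The following questions were left open. The first three are from the introduction and Remarks 1 and 2 of the arXiv version of [1]. The last is Question 1 of [2].

1. Is $c^*$ finite? This is conjectured in [1].
2. Is $c^*=2$?
3. Does the theorem of [1] hold with $\operatorname{var}_n g$ in place of $r_n$, for some positive constant?
4. Is there a monotone $g$-function with several $g$-measures and variations in $\ell^p$ for some finite $p$?

### New results

**Theorem 1.** The explicit $g$-function (3) below satisfies $r_n\le 200/\sqrt n$ for all $n\ge1$ and has at least two $g$-measures.

**Theorem 2.** The $g$-measure is unique if
$$\liminf_{n\to\infty}\frac1{\log n}\sum_{k<n}r_k^2<8 .$$
In particular, it is unique if $\limsup\sqrt n\,r_n<2\sqrt2$.

**Theorem 3.**
(a) On every alphabet there is a $g$-function with $r_n\le4.2/\sqrt n$ for all $n\ge1$ and at least two $g$-measures.

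(b) For every $\delta>0$ there is a $g$-function on two letters with $\operatorname{var}_ng\le\delta/\sqrt n$ for all $n\ge1$ and at least two $g$-measures.

On an ordered alphabet, $g$ is *monotone* if $g(\cdot\mid x)$ is stochastically nondecreasing in each symbol of $x$.

**Theorem 4.** On the alphabet $\{\pm1\}^2$ used in [2], there is a $g$-function with $r_n=O(n^{-1/2}\log^5n)$ and at least two $g$-measures that is monotone both for the product order and for a total order.

Thus the four answers are yes, no, no and yes, and
$$2\sqrt2\le c^*\le4.2 .$$
We do not determine the exact value of $c^*$.

### Method and credit

Our comparisons with autonomous chains loosely echo Shao's treatment of state-dependent regime switching [8]. He realises jumps by Skorokhod's interval representation, with the same randomness driving all the processes to be compared. He then bounds an exponential functional of a state-dependent nearest-neighbour switching process by that of an autonomous birth–death chain.

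In Theorem 1 the analogues of the regimes are *length scales*. We design $g$ so that a score at scale $k$ is inherited from scale $k-1$ or $k+1$, depending on the state. Its exponential moment is then controlled by an autonomous birth–death chain. Unlike in [2, 3], the signal-to-noise ratio need not grow with the scale, and this is what allows the rate $n^{-1/2}$.

For Theorem 2 we use common uniform variables to couple blocks of symbols. Block couplings controlled by a Markov chain were already used in [7, 1]. Our gain comes from Lemma 5, a change of measure of the kind familiar from hypothesis testing.

Theorem 3 needs a further idea: the hand-built scores are replaced by weighted likelihood-ratio tests, chosen by a fixed-point argument. Theorem 4 combines the multiscale voting of [3] with an auxiliary i.i.d. coordinate, as in [2].

We use the following standard fact repeatedly.

> **(L)** If $g$-functions $g_j$ converge uniformly to a $g$-function $g$, and $\mu_j$ is a $g_j$-measure, then every weak limit point of $(\mu_j)$ is a $g$-measure.

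Indeed, the identities $\mu_j[wb]=\int \mathbf 1\{x\text{ ends in }w\}\,g_j(b\mid x)\,d\mu_j$ pass to the limit. Throughout, $[u]_B=\max(-B,\min(B,u))$.

## 2. An explicit example: proof of Theorem 1

### Construction

The alphabet is $\{\pm1\}^2$. Write $X_t=(X_t^0,X_t^1)$, and read superscripts and the relation $\equiv$ modulo $2$. Let $L_k=4^{k+5}$ for $k\ge1$.

For any sequence $X$, set $h_0=0$ and, for $k\ge1$,
$$h_k(t)=\frac1{L_k}\sum_{s=t-L_k}^{t-1}\Big(h_{k-1}(s-L_k)+\sqrt{L_k}\Big(X_s^k-\sum_{\substack{1\le j<k\\ j\equiv k}}\frac{a_j(s)}{\sqrt{L_j}}\Big)\Big),\tag{1}$$
$$a_k(t)=\big[\,h_{k+1}(t-L_k)-h_{k-1}(t-L_k)\,\big]_9 .\tag{2}$$
These functions are defined in the order $h_1,h_2,a_1,h_3,a_2,h_4,\dots$. They are all odd in $X$.

By induction, $h_k(t)$ depends only on the symbols at times in $[t-3L_k,t)$, and $a_k(t)$ only on those in $[t-13L_k,t)$. The induction uses
$$2L_k+3L_{k-1}\le3L_k,\qquad L_k+13L_{k-2}\le 3L_k,\qquad L_k+3L_{k+1}=13L_k.$$

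Define
$$f^i(t)=\sum_{k\equiv i}\frac{a_k(t)}{\sqrt{L_k}},\qquad 
g(b\mid \dots,X_{t-1})=\frac{(1+b^0f^0(t))(1+b^1f^1(t))}4 .\tag{3}$$
Since $|f^i|\le9/32$, the function $g$ is positive. If two pasts agree in their last $n$ symbols, then $a_k$ can differ only when $13L_k>n$. Hence
$$r_n\le\frac{32}{23}\sum_{k:\,13L_k>n}\frac{18}{\sqrt{L_k}}\le\frac{32}{23}\cdot36\sqrt{\frac{13}n}<\frac{200}{\sqrt n}.$$

### A boundary condition at scale K

Fix $K\ge2$. Put $\tilde a_k=a_k$ for $k<K$, $\tilde a_K=9$, and $\tilde a_k=0$ for $k>K$. Define $\tilde f^i$ and $g_K$ by (3) with $\tilde a_k$ in place of $a_k$. Then $g_K\to g$ uniformly.

Let $X$ have the law of a $g_K$-measure, and let $\mathcal F_t=\sigma(X_s:s<t)$. Set
$$N_k(t)=L_k^{-1/2}\sum_{s=t-L_k}^{t-1}\big(X_s^k-\tilde f^k(s)\big).$$
The summands are martingale differences, each with conditional range of length $2$. Hoeffding's lemma gives
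$$\mathbb E\big[e^{-N_k(t)}\mid\mathcal F_{t-L_k}\big]\le e^{1/2}.\tag{4}$$

For $1\le k\le K$, the contributions of the lower scales cancel in (1), leaving
$$h_k(t)=N_k(t)+\frac1{L_k}\sum_{s=t-L_k}^{t-1}\Big(h_{k-1}(s-L_k)+\tilde a_k(s)+\sum_{j>k,\ j\equiv k}\tilde a_j(s)\sqrt{L_k/L_j}\Big).$$
The innermost sum has absolute value at most $9\sum_{i\ge1}4^{-i}=3$. Also $u+[v-u]_9\ge\min(v,u+9)$ for all real $u,v$. Therefore
$$h_k(t)\ge N_k(t)-3+\frac1{L_k}\sum_{s=t-L_k}^{t-1}\min\big\{h_{k+1}(s-L_k),\ h_{k-1}(s-L_k)+9\big\},\tag{5}$$
where the first entry of the minimum is omitted when $k=K$.

### Comparison with a birth–death chain

The minimum in (5) is a state-dependent switch to a neighbouring scale. We remove the dependence on the state by using $e^{-\min(u,v)}\le e^{-u}+e^{-v}$.

Put $u_k=e^{9k/2}\,\mathbb Ee^{-h_k(0)}$ for $0\le k\le K$, and $u_{K+1}=0$. These numbers are finite, and $u_0=1$. The average in (5) is $\mathcal F_{t-L_k}$-measurable. So (4), Jensen's inequality for that average, and stationarity give
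$$u_k\le e^{7/2}e^{-9/2}(u_{k-1}+u_{k+1})=\frac2e\cdot\frac{u_{k-1}+u_{k+1}}2,\qquad1\le k\le K.$$
Let $S$ be simple random walk started at $k$, and let $\tau$ be its hitting time of $\{0,K+1\}$. Iterating the last inequality gives
$$u_k\le\mathbb E\big[(2/e)^\tau u_{S_\tau}\big]\le1 .$$

In particular $\mathbb Ee^{-h_1(0)}\le e^{-9/2}$, so $\mathbb Eh_1(0)\ge9/2$. By (1), $\mathbb Eh_1(0)=64\,\mathbb EX_0^1$. Thus $\mathbb EX_0^1\ge9/128$ for every $K$.

By (L), some $g$-measure satisfies $\mathbb EX^1_0\ge9/128$. Since $f^0$ and $f^1$ are odd, its image under $X\mapsto-X$ is also a $g$-measure, and the two are different. ∎

## 3. Uniqueness: proof of Theorem 2

Put $\rho_k=e^{3r_k}r_k^2$ and $V_n=\sum_{k=0}^{n-1}\rho_k$.

**Lemma 5.** Let $0<s\le1$, and let the pasts $x,y$ agree in their last $n$ symbols. Let $P,Q$ be the laws of the next $m$ symbols generated by $g$ from $x$ and $y$. Then
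$$\sum_{w\in A^m}\min(P(w),Q(w))\ge2^{-1-1/s}e^{-D},\qquad D=\frac{1+s}8(V_{n+m}-V_n).$$

*Proof.* Let $M$ be the law on $A^m$ which, after producing a word $v$, draws the next symbol from $(p+q)/2$, where $p=g(\cdot\mid xv)$ and $q=g(\cdot\mid yv)$.

Put $r=r_{n+|v|}$ and $u=(q-p)/(2p)$. Then $\sum_bp(b)u(b)=0$, $|u|\le re^r/2$ and $1+u\ge e^{-r}$. Taylor's formula gives
$$(1+u)^{1+s}\le1+(1+s)u+\tfrac12s(1+s)e^ru^2 .$$
Hence
$$\sum_bp(b)(1+u(b))^{1+s}\le\exp\big(s(1+s)\rho_{n+|v|}/8\big).$$
Summing over the symbols of $w$, from last to first, we obtain $\sum_wM(w)^{1+s}P(w)^{-s}\le e^{sD}$.

By Hölder's inequality, $M(E)^{1+s}\le e^{sD}P(E)^s$ for every $E\subset A^m$. That is, $P(E)\ge M(E)^{1+1/s}e^{-D}$. By symmetry the same holds for $Q$.

Take $E=\{w:P(w)\le Q(w)\}$. The sum in the lemma equals $P(E)+Q(E^c)$, and one of $E$, $E^c$ has $M$-measure at least $1/2$. ∎

### Parameters

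Since $r_k\to0$, the hypothesis of Theorem 2 gives $\liminf V_n/\log n<8$. Choose $s\in(0,1]$ and $\theta\in(0,1)$ such that
$$(1+s)V_n/8\le\theta\log n\quad\text{for infinitely many }n.\tag{6}$$
Let $\sigma=2^{-1-1/s}$, and choose an integer $K\ge2$ with $\sigma K^{1-\theta}\ge1$. For $j\ge0$ put
$$n_j=K^j-1,\qquad \ell_j=n_{j+1}-n_j=(K-1)K^j,$$
$$p_j=\sigma\exp\Big(-\frac{1+s}8(V_{n_{j+1}}-V_{n_j})\Big),\qquad\pi_j=\prod_{i<j}p_i .$$
If $n$ satisfies (6) and $n_j\le n<n_{j+1}$, then $\pi_j\ge\sigma^jK^{-\theta(j+1)}$, so $\pi_j\ell_j\ge K^{-\theta}$. This happens for infinitely many $j$. Therefore
$$D_J:=\sum_{j=0}^J\pi_j\ell_j\longrightarrow\infty\qquad(J\to\infty).$$

### The coupling

Let $\mu,\nu$ be $g$-measures and fix $J$. Sample one past from each. We extend both pasts block by block, using independent uniform variables on $[0,1)$. We keep track of a level in $\{0,\dots,J\}$, initially $0$, such that at level $j$ the two current pasts agree in their last $n_j$ symbols.

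At level $j$, let $P,Q$ be the laws of the next $\ell_j$ symbols of the two sequences. Partition $[0,p_j)$ into intervals labelled by the words $w\in A^{\ell_j}$, with lengths proportional to $\min(P(w),Q(w))$. By Lemma 5, the interval labelled $w$ has length at most $\min(P(w),Q(w))$. We can therefore label $[p_j,1)$ in two ways, so that the total length labelled $w$ is $P(w)$ in the first labelling and $Q(w)$ in the second.

Draw one uniform variable $U$ and append its two labels to the respective sequences. Call the block *successful* if $U<p_j$. In that case the two new blocks are equal. Move to level $j+1$ if the block is successful and $j<J$. Otherwise return to level $0$.

Given the history, each block has a predetermined length and the law prescribed by $g$. So the two sequences have laws $\mu$ and $\nu$. The level is an autonomous Markov chain, since its moves depend only on the uniform variables. Its cycles from level $0$ are i.i.d., and a cycle contains $D_J$ symbols on average.

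### Conclusion

Fix $n$, choose $i$ with $n_i\ge n$, and let $J>i$. Call a time *good* if it lies in a successful block of level at least $i$. At a good time the last $n$ symbols of the two sequences agree. The mean number of good times in a cycle is
$$\sum_{j=i}^J\pi_{j+1}\ell_j\ge\frac{D_J-D_i}K .$$
By the law of large numbers, the fraction of good times converges, almost surely and in mean, to a limit that is at least $(1-D_i/D_J)/K$.

At any fixed time, the probability that the last $n$ symbols agree is at most $\sum_{w\in A^n}\min(\mu[w],\nu[w])$. Letting $J\to\infty$, we get
$$\sum_{w\in A^n}\min(\mu[w],\nu[w])\ge1/K\qquad\text{for all }n.\tag{7}$$

The $g$-measures form a compact convex set whose extreme points are ergodic. If uniqueness failed, we could take $\mu\ne\nu$ both ergodic. The ergodic theorem, applied to the frequency of a word on which they differ, would make the left side of (7) tend to $0$. This is a contradiction. ∎

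## 4. The constant 4.2: proof of Theorem 3

We study the Hellinger affinity of two stationary laws on words of length $n$. By stationarity, a word can be lengthened at either end. Extending it into the past yields tests that distinguish the two laws. If $g$ acts on those tests, then extending it into the future must reduce the affinity. A fixed point makes the tests and the laws consistent with each other.

**Lemma 6.** There are $c\in(0,4.2)$ and $\kappa,\gamma>0$ such that
$$\frac c2\,\frac{\sqrt{1-z^2}}z+\kappa\Big(2z-\frac1z\Big)-z^2-1\ge\gamma\qquad(0<z\le1).$$

*Proof.* It suffices to make
$$G_{c,\kappa}(z)=\tfrac c2\sqrt{1-z^2}+\kappa(2z^2-1)-z^3-z$$
strictly positive on $[0,1]$. From $\sqrt{1-z^2}\ge1-z^2/2-z^4/2$ we get
$$G_{4.2,\,2}(z)\ge(1-z)\,(0.1-0.9z+2.05z^2+1.05z^3).$$
The quadratic $0.1-0.9z+2.05z^2$ has discriminant $-0.01$. So $G_{4.2,\,2}$ is positive on $[0,1)$ and vanishes at $1$.

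Increase $\kappa$ slightly. This makes $G$ positive on $[0.8,1]$, where $2z^2-1>0$, and keeps it positive on $[0,0.8]$. Then decrease $c$ slightly. ∎

### Step 1. Finite-range kernels

Take $A=\{\pm1\}$. Choose $n_0$ so large that $\eta=c/(2\sqrt{n_0})$ satisfies $\eta<1/2$ and $c/(1-\eta)\le4.2$. Put $\omega_n=\frac c4n^{-3/2}$ for $n>n_0$, and $\omega_n=0$ otherwise.

Let $N$ be large enough that $\varepsilon=\kappa/\sqrt N\le\eta$. Below, $C$ denotes constants independent of $N$.

For a family $a=(a(w))_{1\le|w|\le N}$ of numbers in $[-1,1]$, indexed by words, define
$$f(x)=\sum_{n=1}^N\omega_n\,a(x_{-n}\cdots x_{-1}).$$
For every such family,
$$|f|\le\eta,\qquad\operatorname{var}_nf\le c/\sqrt n\quad(n\ge1).\tag{8}$$

Let $P$ and $Q$ be the stationary laws for the kernels
$$\tfrac12\big(1+b(f(x)+\varepsilon)\big)\qquad\text{and}\qquad\tfrac12\big(1+b(f(x)-\varepsilon)\big).$$
These are positive Markov kernels of order $N$. So the word probabilities $P(w),Q(w)$ are positive, uniquely determined, and continuous in $a$.

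Words are written in time order. Stationarity gives $P(w)=\sum_bP(wb)=\sum_bP(bw)$, and likewise for $Q$. Put
$$R(w)=\sqrt{P(w)Q(w)},\qquad O_n=\sum_{|w|=n}R(w)\le1,$$
$$\Delta(w)=\mathbb E_P[f\mid w]-\mathbb E_Q[f\mid w]+2\varepsilon,$$
where we condition on the past ending in $w$. Thus $\Delta(w)$ is the difference between the two conditional means of the next symbol.

Two laws $p,q$ on $\{\pm1\}$ with means $u,v$ satisfy
$$\Big(\sum_b\sqrt{p(b)q(b)}\Big)^2=\frac{1+uv+\sqrt{(1-u^2)(1-v^2)}}2\le1-\frac{(u-v)^2}4 .$$
Extending words to the right, we conclude that
$$O_n-O_{n+1}\ge\frac18\sum_{|w|=n}R(w)\Delta(w)^2 .\tag{9}$$

### Step 2. The tests and the fixed point

We now extend words to the left. We define nonnegative numbers $\alpha(w),\beta(w)$ for $|w|\le N$ such that
$$\alpha(w)\beta(w)=|w|^2R(w)^2.\tag{10}$$
Start with $\alpha(\varnothing)=\beta(\varnothing)=0$. For $|w|=n<N$, let $\lambda(w)$ be the unique positive solution of
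$$\big(\alpha(w)+\lambda R(w)\big)\big(\beta(w)+\lambda R(w)\big)=(n+1)^2R(w)^2,$$
and set
$$\alpha(bw)=\big(\alpha(w)+\lambda(w)R(w)\big)\frac{P(bw)}{P(w)},\qquad
\beta(bw)=\big(\beta(w)+\lambda(w)R(w)\big)\frac{Q(bw)}{Q(w)}.$$
This preserves (10). The difference $d=\alpha-\beta$ satisfies
$$\sum_bd(bw)=d(w).\tag{11}$$

All these quantities are continuous in $a$. By Brouwer's theorem, the map $a\mapsto([a(w)+d(w)]_1)_w$ has a fixed point. From now on $a$ is such a fixed point, so
$$a(w)d(w)=|d(w)|\qquad(1\le|w|\le N).\tag{12}$$

We record some identities, omitting the argument $w$. We have $\lambda(\varnothing)=1$. For $1\le|w|=n<N$, put $z=2nR/(\alpha+\beta)$. By (10), $z\in(0,1]$, and the equation for $\lambda$ reads $\lambda^2+2n\lambda/z=2n+1$. Hence
$$\lambda\le1,\qquad z\le\lambda\le z+\frac1{2n},\qquad|d|=2nR\,\frac{\sqrt{1-z^2}}z .\tag{13}$$
Let $T_n=\sum_{|w|=n}(\alpha+\beta)$. Then $T_0=0$ and, for $n<N$,
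$$T_{n+1}-T_n=2\sum_{|w|=n}\lambda R\le2,\qquad T_n=2n\sum_{|w|=n}\frac Rz\quad(n\ge1).\tag{14}$$

### Step 3. An identity

Let $\Sigma=\sum_{0\le|w|<N}\lambda(w)R(w)\Delta(w)$. For a word $x$ of length $N$, the recursion gives
$$\alpha(x)=P(x)\sum_w\frac{\lambda(w)R(w)}{P(w)},$$
where $w$ runs over the proper suffixes of $x$, including the empty one. The same formula holds for $\beta$ with $Q$. Therefore
$$\sum_{|x|=N}f(x)d(x)=\sum_{|w|<N}\lambda R\,\big(\mathbb E_P[f\mid w]-\mathbb E_Q[f\mid w]\big)=\Sigma-\varepsilon T_N .$$
Evaluating the left side by (11) and (12), we find
$$\Sigma=\sum_{n=1}^N\omega_n\sum_{|w|=n}|d(w)|+\kappa\,\frac{T_N}{\sqrt N}.\tag{15}$$

### Step 4. Two estimates

For a function $F$ on $(0,1]$, write
$$\langle F\rangle=\sum_{n=1}^{N-1}\frac1{\sqrt n}\sum_{|w|=n}R(w)F(z(w)).$$

*Lower bound.* By (13), the first term of (15) is at least $\frac c2\langle\sqrt{1-z^2}/z\rangle-C$. The constant accounts for the indices $n\le n_0$, where we use $\sum_{|w|=n}|d|\le T_n\le2n$.

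For the second term, telescope and use $n^{-1/2}-(n+1)^{-1/2}\le\frac12n^{-3/2}$, together with (14) and $\lambda\ge z$:
$$\frac{T_N}{\sqrt N}\ge\sum_{n=1}^{N-1}\Big(\frac{T_{n+1}-T_n}{\sqrt{n+1}}-\frac{T_n}{2n^{3/2}}\Big)\ge\Big\langle2z-\frac1z\Big\rangle-C .$$
Thus
$$\Sigma\ge\Big\langle\frac c2\,\frac{\sqrt{1-z^2}}z+\kappa\Big(2z-\frac1z\Big)\Big\rangle-C.\tag{16}$$

*Upper bound.* The empty word contributes at most $2$ to $\Sigma$. For $|w|=n\ge1$ we have
$$\lambda\Delta\le\frac{\sqrt n}4\Delta^2+\frac{\lambda^2}{\sqrt n},$$
and $\lambda^2\le z^2+1/n$ by (13). So (9) gives
$$\Sigma\le\sum_{n=1}^{N-1}2\sqrt n\,(O_n-O_{n+1})+\langle z^2\rangle+C .$$
By summation by parts, the sum on the right is at most
$$\sum_{n=1}^{N-1}2(\sqrt n-\sqrt{n-1})\,O_n\le\langle1\rangle+C.$$
Hence
$$\Sigma\le\langle1+z^2\rangle+C.\tag{17}$$

Combining (16), (17) and Lemma 6 gives $\gamma\langle1\rangle\le C$. That is,
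$$\sum_{n=1}^{N-1}\frac{O_n}{\sqrt n}\le C/\gamma\qquad\text{uniformly in }N.\tag{18}$$

### Step 5. The limit

By (8) and the Arzelà–Ascoli theorem, there is a sequence $N\to\infty$ along which $f$ converges uniformly to some $f_\infty$ satisfying (8), and $P,Q$ converge weakly to some $\mu^+,\mu^-$. Put $g(b\mid x)=\frac12(1+bf_\infty(x))$. Then
$$r_n\le\frac{c}{(1-\eta)\sqrt n}\le\frac{4.2}{\sqrt n}.$$
Since $\varepsilon\to0$, both $\mu^+$ and $\mu^-$ are $g$-measures by (L). By (18) and Fatou's lemma,
$$\sum_{n\ge1}\frac1{\sqrt n}\sum_{|w|=n}\sqrt{\mu^+[w]\,\mu^-[w]}<\infty .$$
If $\mu^+=\mu^-$, every inner sum would equal $1$ and the series would diverge. So $\mu^+\ne\mu^-$.

For a larger alphabet, take a surjection $\phi:A\to\{\pm1\}$ and the kernel $g(\phi b\mid\phi x)/|\phi^{-1}(\phi b)|$. It has the same $r_n$. Each of $\mu^\pm$ lifts to a measure for this kernel by choosing preimages independently and uniformly. This proves (a).

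For (b), fix $p\in(0,1/2)$. In Step 1, use instead the kernels that give the symbol $+1$ probability $p+\sqrt{2p}\,(f\pm\varepsilon)$. Take $n_0$ so large that these probabilities lie in $[p/2,2p]$, and keep the definition of $\Delta$.

The conditional probabilities $p_1,p_2$ of $+1$ after $w$ now differ by $\sqrt{2p}\,\Delta(w)$. One minus the affinity of the two conditional laws is therefore at least
$$\tfrac12(\sqrt{p_1}-\sqrt{p_2})^2=\frac{2p\,\Delta(w)^2}{2(\sqrt{p_1}+\sqrt{p_2})^2}\ge\frac{\Delta(w)^2}8 .$$
So (9) still holds, and Steps 2–4 are unchanged. The limiting kernel has two $g$-measures and satisfies $\operatorname{var}_ng\le c\sqrt{2p}/\sqrt n$. Choosing $p$ small proves (b). ∎

## 5. A monotone example: proof of Theorem 4

### Construction

Write the symbols as $(X_t,Y_t)\in\{\pm1\}^2$. The total order is
$$(-,-)<(+,-)<(-,+)<(+,+),$$
which extends the product order.

Let $k$ range over the integers $k\ge k_0$, where $k_0\ge2$ will be large. Put
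$$m_k=\lceil2\log_2k\rceil,\qquad p_k=2^{-m_k},\qquad L_k=4^k,\qquad\varepsilon_k=k^42^{-k}.$$
Since $\sum p_k<1$, Kraft's theorem gives words $c_k\in\{\pm1\}^{m_k}$, none of which is a prefix of another. Define
$$I_k(t)=\mathbf 1\{(Y_{t-1},\dots,Y_{t-m_k})=c_k\},\qquad S_k(t)=\sum_{i=1}^{m_k}Y_{t-i},\qquad B(t)=\sum_k\varepsilon_kS_k(t).$$
At each time, at most one $I_k(t)$ is nonzero. Let $\beta_k=\mathbb E[I_k(0)B(0)]$, computed for i.i.d. fair signs $Y$. Set
$$H_k(t)=\frac1{\varepsilon_kp_kL_k}\sum_{s=t-m_k-L_k}^{t-m_k-1}\big(I_k(s)X_s+Y_s+S_k(s)-\beta_k\big),\qquad a_k(t)=[H_{k+1}(t)]_1,$$
$$f(t)=\sum_k\varepsilon_k\big(I_k(t)a_k(t)+S_k(t)\big),\qquad g\big((x,y)\mid\text{past before }t\big)=\frac{1+xf(t)}4 .$$

Take $k_0$ so large that $\sum\varepsilon_k(m_k+1)\le1/2$. Then $|f|\le1/2$. The $k$-th term of $f$ has size at most $\varepsilon_k(m_k+1)$ and depends on $O(4^k)$ preceding symbols. Hence $r_n=O(n^{-1/2}\log^5n)$.

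### Monotonicity

Raising a symbol at time $u$ either raises $X_u$ with $Y_u$ fixed, or raises $Y_u$ and changes $X_u$ arbitrarily. The first move cannot decrease any $H_k$ or $f$.

Consider the second move. In the summand $s=u$ of $H_k$, the gain of $2$ in $Y_u$ covers any loss in $I_k(u)X_u$. In a summand with $u<s\le u+m_k$, the gain of $2$ in $S_k(s)$ covers any change in $I_k(s)X_s$. The other summands are unchanged. So no $H_k$ or $a_k$ decreases.

If $I_k(t)$ is unchanged, the $k$-th term of $f(t)$ therefore does not decrease. If $I_k(t)$ changes, then $I_k(t)a_k(t)$ changes by at most $1$, while $S_k(t)$ gains $2$. Thus $f$ is nondecreasing in every symbol.

Given the past, $Y_t$ is a fair sign independent of $X_t$, and $X_t$ has mean $f(t)$. So $g$ is monotone for both orders.

### Two measures

Fix $K>k_0$. Let $\tilde a_k=a_k$ for $k<K$ and $\tilde a_k=1$ for $k\ge K$. Define $\tilde f$ and $g_K$ using $\tilde a_k$. Then $g_K\to g$ uniformly.

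We work under a $g_K$-measure. The $Y_t$ are i.i.d. fair signs, and $\xi_t=X_t-\tilde f(t)$ are martingale differences of variance at most $1$. The variable $\tilde a_k(t)$ depends only on symbols before time $t-m_k$, so it is independent of $I_k(t)$, which has mean $p_k$.

Since $I_k(s)X_s=I_k(s)\big(\xi_s+B(s)+\varepsilon_k\tilde a_k(s)\big)$, we have
$$1-H_k(t)=\frac1{p_kL_k}\sum_sI_k(s)\big(1-\tilde a_k(s)\big)-\frac{Z_k}{\varepsilon_kp_kL_k},\tag{19}$$
where $s$ runs over the window defining $H_k(t)$, and
$$Z_k=\sum_sI_k(s)\xi_s+\sum_s\big(Y_s+S_k(s)+\varepsilon_k(I_k(s)-p_k)\big)+\sum_s\big(I_k(s)B(s)-\beta_k\big).$$

The first sum has $L^2$ norm at most $\sqrt{L_k}$. For the others we use the following fact: a sum of $L$ consecutive centred variables, each of $L^2$ norm at most $v$ and independent at distance at least $m$, has norm at most $v\sqrt{2mL}$.

Apply this to the second sum with $v=m_k+2$ and $m=m_k+1$. In the third sum, expand $B=\sum_j\varepsilon_jS_j$ and apply it to each $I_kS_j-\mathbb E[I_kS_j]$, with $v=m_j$ and $m=\max(m_j,m_k)$. Since $\sum_j\varepsilon_jm_j^{3/2}<\infty$, we get
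$$\|Z_k\|_2\le Cm_k^{3/2}\sqrt{L_k},$$
with $C$ independent of $k$, $k_0$ and $K$.

Let $e_k=\mathbb E[1-\tilde a_k(0)]$. For $k_0<k\le K$ we have $1-\tilde a_{k-1}\le(1-H_k)^+$ and $\varepsilon_kp_k\sqrt{L_k}\ge k^2/2$. So (19) and the independence noted above give
$$e_{k-1}\le e_k+2Cm_k^{3/2}k^{-2}.$$
The error terms are summable, and $e_k=0$ for $k\ge K$. If $k_0$ is large enough, independently of $K$, then $e_k\le1/2$ for every $k$. Hence
$$\mathbb EX_0=\sum_k\varepsilon_kp_k(1-e_k)\ge\frac12\sum_k\varepsilon_kp_k>0 .$$
By (L), some $g$-measure has $\mathbb EX_0>0$.

Now take $\tilde a_k=-1$ for $k\ge K$. The same argument applies to $1+H_k$ and $1+\tilde a_k$, since only the signs of the error terms change. It gives a $g$-measure with $\mathbb EX_0<0$. ∎
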